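\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\p{\partial}
\def\ve{\epsilon}
\def\vt{\vartheta}
\def\cR{\mathcal R}
\newcommand{\step}[1]{\par\medskip\noindent\underline{\bf #1}\par\smallskip}

\begin{document}

\title{Finite-time accumulation of singularities for the 1-D compressible Euler equations with an open set of small smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that entropy solutions of the 1-D full compressible Euler equations are not generically piecewise smooth. For every adiabatic exponent $\gamma>1$, piecewise smoothness is lost in finite time for an open set of arbitrarily small smooth initial data. When $\gamma>5/3$, infinitely many shocks and contact discontinuities accumulate at one point, and the solution has infinitely many jumps at that time. Thus Schaeffer's regularity theorem does not extend to gas dynamics. The proof first constructs three shocks from nondegenerate blowup points. It then shows that two waves overtaking a suitable shock reproduce themselves, in a stable way, on a smaller scale. As an application, we obtain infinitely many shocks in a bounded region for an open set of smooth 2-D steady supersonic incoming flows. This holds for every $\gamma>1$ in an explicit range of Mach numbers, which includes air at Mach $2$.
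\end{abstract}

\noindent{\bf Keywords:} Euler equations, shock formation, generic regularity, wave interaction

\tableofcontents

\section{Introduction}

Smooth solutions of genuinely nonlinear conservation laws break down in finite time even for small data. For nondegenerate data the first singularity is well understood: the gradient blows up at one point, and one shock issues from that point. One would like to continue this description, one shock and one interaction at a time. We show that in gas dynamics finitely many such steps need not suffice on a bounded time interval, and that a small perturbation of the data does not repair this.

We study the Cauchy problem for a polytropic gas in Lagrangian coordinates,
\begin{equation}\label{euler}
\begin{cases}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \mathcal E_t+(pu)_x=0,\\
U(0,x)=U_0(x),
\end{cases}
\end{equation}
where $U=(v,u,\mathcal E)$, $\mathcal E=\frac{u^2}{2}+\frac{pv}{\gamma-1}$ and $\gamma>1$. The eigenvalues are $\lambda_1=-c$, $\lambda_2=0$, $\lambda_3=c$, with $c=\sqrt{\gamma p/v}$. The first and third fields are genuinely nonlinear, and the second is linearly degenerate. Fix a state $U^*$ with $v,p>0$. We call $U_0$ \emph{small} if it is close to $U^*$ and has small total variation. For such data, \eqref{euler} has a unique global entropy solution in the sense of \cite{Glimm,Bressan}.

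The blowup of derivatives for general systems goes back to John \cite{John}, and its geometric mechanism was described by Alinhac \cite{Alinhac}. A shock starting from a nondegenerate blowup point was constructed by Lebaud \cite{Lebaud} for the $p$-system, and by Yin \cite{Yin} and Buckmaster--Drivas--Shkoller--Vicol \cite{BDSV} for symmetric Euler flows. Ding--Yin \cite{DY} did this for general $n\times n$ systems with small data; see also \cite{YZ,ACG}. For isentropic flow, Chen--Hu--Shen \cite{CHS} recently described the generic solution up to the first singular time. These results stop at, or soon after, the first blowup.

The model for a global result is the theorem of Schaeffer \cite{Schaeffer}. For a convex scalar law and generic smooth data, the solution is smooth outside a locally finite family of curves. Such structure is an assumption in many approximation results, for instance \cite{GX}. Dafermos--Geng \cite{DG} proved generic regularity for a special $2\times2$ system. The work closest to ours is that of Caravenna--Spinolo \cite{CS}, who disproved it for an artificial $3\times3$ system introduced by Baiti--Jenssen \cite{BJ}. In their example, waves are trapped between two converging shocks of the middle family. The middle field of \eqref{euler} carries no shocks, so this mechanism is not available. To our knowledge, the question has remained open for the Euler equations.

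For a system one must allow weak singularities along characteristics. We call $U$ \emph{piecewise smooth} in an open set if there is a locally finite family of arcs, meeting only at end points, such that:
\begin{itemize}
\item each arc is a shock or a characteristic (contact discontinuities are $2$-characteristics);
\item $U$ is $C^\infty$ off the arcs, and extends smoothly from each side to the interior of each shock arc.
\end{itemize}
Nothing is required at the end points or along the characteristic arcs. Our main result is the following.

\begin{theorem}\label{main}
Let $\gamma>1$. There is a function $\bar U$, with $\bar U-U^*\in C_0^\infty(\mathbb R)$ and arbitrarily small total variation, together with a bounded interval $I$ and numbers $T,d>0$, with the following property. Let $U$ be the entropy solution of \eqref{euler} with any small $C^\infty$ data satisfying
\begin{equation}\label{open}
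\|U_0-\bar U\|_{C^4(I)}<d.
\end{equation}
\begin{itemize}
\item[(i)] $U$ is not piecewise smooth in $(0,T)\times\mathbb R$.
\item[(ii)] If $\gamma>5/3$, there is a point $(t_*,x_*)$ with $t_*<T$, every neighbourhood of which contains infinitely many $1$-shocks, $3$-shocks and contact discontinuities. Moreover, $U(t_*,\cdot)$ has infinitely many jumps, which accumulate at $x_*$.
\end{itemize}
\end{theorem}

\begin{remark}
After a dilation of $(t,x)$, the function $\bar U-U^*$ is as small as we please in any given $C^k$ norm. The set \eqref{open} contains an open subset of $U^*+\mathcal S(\mathbb R)$, so it meets every residual set of data. It also contains real analytic data. By \cite{Wagner}, the theorem transfers to Eulerian coordinates.
\end{remark}

\begin{remark}
For $1<\gamma\le5/3$ the proof of (i) is by contradiction, and the accumulating singularities are jumps of derivatives. We do not claim that the number of shocks is infinite in this range. For steady supersonic flows, conclusion (ii) is obtained for every $\gamma>1$ in Theorem \ref{steady}.
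\end{remark}

The mechanism is as follows. An acoustic wave that overtakes a shock leaves behind a reflected acoustic wave and an entropy wave. Suppose that two waves arrive, at times $0$ and $1$. The reflection of the second is turned back by the entropy wave of the first, and reaches the shock at a time $N$, the Doppler factor of the shock. To leading order, all later arrival times are polynomials in $N$ with integer coefficients. If $N$ is slightly larger than an integer, two of them nearly coincide, and the initial situation recurs on a smaller scale. The only geometric parameter of a pair of waves is its scale, which makes the recurrence stable.

The strengths of the successive waves decay doubly exponentially, so an unexpected interaction could cancel one of them. We therefore determine \emph{all} discontinuities in the relevant region and prove that no others form.

Here is the plan. In \S2 we collect the interaction formulas and the equations for derivatives. In \S3 we construct three shocks from an open set of smooth data. Part (ii) of Theorem \ref{main} is proved in \S4, and part (i) in \S5. Steady flows are treated in \S6.

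\section{Waves and their interactions}

All states are close to $U^*$. A \emph{front} is a Lax shock or a contact discontinuity, and a \emph{fan} is a centered rarefaction wave. We write $f\asymp g$ if $f/g$ lies between two positive constants.

\subsection{Wave curves}

Use the coordinates $(\ell,u,\vt)$, where $\ell=\log p$ and $\vt=\log(pv)$. Put $\kappa=\frac{\gamma-1}{\gamma}$ and $\omega=\frac{\gamma+1}{2\gamma}$. The entropy is $S=\vt-\kappa\ell$. Across a contact only $\vt$ jumps, and its \emph{strength} is $\vt_{\rm right}-\vt_{\rm left}$. The strength $\alpha$ of a $1$- or $3$-wave is the increase of $\ell$ from the state ahead to the state behind, so shocks have $\alpha>0$. If the state ahead is $(\ell,u,\vt)$, the state behind is
\begin{equation}\label{curve}
\big(\ell+\alpha,\ u\pm F(\alpha,\vt),\ \vt+\Theta(\alpha)\big),\qquad \Theta(\alpha)=\kappa\alpha+H(\alpha),
\end{equation}
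with the sign $+$ for $3$-waves \cite{CF}. For $\alpha\le0$ we have $H=0$ and $F=\int_0^\alpha h(\vt+\kappa z)\,dz$, where $h(\vt)=(e^\vt/\gamma)^{1/2}$. For $\alpha>0$ and $z=e^\alpha-1$,
\[
F=\frac{h(\vt)z}{\sqrt{1+\omega z}},\qquad e^{\Theta}=\frac{(1+z)(1+(1-\omega)z)}{1+\omega z}.
\]
The functions $F$ and $H$ are $C^2$, and
\begin{equation}\label{signs}
h>0,\qquad h'>0,\qquad H(\alpha)=\frac{\gamma^2-1}{12\gamma^3}\alpha^3+O(\alpha^4)\quad(\alpha>0).
\end{equation}
The reflection coefficient of a shock of strength $\sigma$ is
\begin{equation}\label{refl}
\cR=\frac{h(\vt+\Theta(\sigma))-F_\alpha(\sigma,\vt)}{h(\vt+\Theta(\sigma))+F_\alpha(\sigma,\vt)}.
\end{equation}
With $z=e^\sigma-1$, the formulas above give
\[
F_\alpha^2-h(\vt+\Theta)^2=\frac{h(\vt)^2\omega z^2(1+z)}{4(1+\omega z)^3}\big(5\omega-4+\omega(4\omega-3)z\big).
\]
Hence, for weak shocks,
\begin{equation}\label{53}
\cR>0\ \text{ if }\gamma>5/3,\qquad \cR<0\ \text{ if }1<\gamma\le5/3.
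\end{equation}
This threshold and the signs in the next lemma are classical; see \cite{CF,CEJ}.

\begin{lemma}\label{inter}
For weak waves the following hold.
\begin{itemize}
\item[(1)] A $1$-shock $\beta$ meeting a contact $\eta$ creates a $3$-wave of strength $(\frac{h'}{2h}+o(1))\beta\eta$. A $3$-shock $\alpha$ meeting it creates a $1$-wave of strength $-(\frac{h'}{2h}+o(1))\alpha\eta$. The incoming fronts continue, with strengths multiplied by $1+o(1)$.
\item[(2)] A $3$-shock $\alpha$ and a $1$-wave $\beta$ emerge from their interaction with strengths $\alpha-\mu$ and $\beta-\mu$, where $\mu=(\frac{\kappa h'}{h}+o(1))\alpha\beta$. They create a contact of strength
\[
\eta=\int_0^\mu\big(H'(\beta-z)-H'(\alpha-z)\big)\,dz.
\]
If $\beta>0$, then $\eta$ has the sign of $\beta-\alpha$, and $|\eta|\le C\alpha\beta(\alpha+\beta)^2$.
\item[(3)] A $3$-wave $\alpha$ overtaking a fixed $3$-shock $\sigma$ creates, as $\alpha\to0$, a $1$-wave of strength $(\cR+o(1))\alpha$ and a contact of strength $(H'(\sigma)(1+\cR)+o(1))\alpha$.
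\end{itemize}
\end{lemma}

\begin{proof}
We equate the total jumps of $\ell,u,\vt$ before and after the interaction. Let $\vt_l,\vt_r$ be the values on the far left and far right.

In (1), let $\alpha'$ be the new $3$-wave. The transmitted wave is $\beta+\alpha'$, and
\[
F(\beta+\alpha',\vt_l)-F(\beta,\vt_l)+F(\alpha',\vt_r)=F(\beta,\vt_l+\eta)-F(\beta,\vt_l).
\]
The two sides equal $(2h+o(1))\alpha'$ and $(h'+o(1))\beta\eta$. The contact changes by $O(\alpha')$. The second case is the mirror image.

In (2), with $\vt$ the value between the incoming waves,
\[
F(\alpha-\mu,\vt+\Theta(\beta))+F(\beta-\mu,\vt+\Theta(\alpha))=F(\alpha,\vt)+F(\beta,\vt).
\]
This gives $\mu$. Also $\eta=\Theta(\beta)+\Theta(\alpha-\mu)-\Theta(\alpha)-\Theta(\beta-\mu)$, and $H'$ is strictly increasing for small positive arguments.

In (3), if $\beta$ is the reflected wave, then
\[
F(\sigma,\vt_r)+F(\alpha,\vt_r+\Theta(\sigma))-F(\beta,\vt_l)=F(\sigma+\alpha+\beta,\vt_r),
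\]
and $\eta=H(\sigma+\alpha+\beta)-H(\sigma)-H(\alpha)-H(\beta)$. Differentiate at $\alpha=0$.
\end{proof}

\subsection{Results used from the general theory}

\noindent{\bf (A) Stability} \cite{Bressan}. Entropy solutions with small data depend Lipschitz continuously on the data in $L^1$. By finite propagation speed, this estimate localizes to any trapezoid whose lateral sides are space-like for all states taken by the two solutions. A small solution made of finitely many smooth pieces, fans and fronts is the entropy solution.

\medskip\noindent{\bf (B) Perturbation of one shock.} Let $(U_-,U_+)$ be a weak $3$-shock of strength $\sigma$. Call a function \emph{$\delta$-close} to it if, for some $X$, it is within $\delta$ of $U_-$ for $x<X$, is within $\delta$ of $U_+$ for $x>X$, and has variation at most $\delta$ off $X$. If $\delta/\sigma$ is small and the data are $\delta$-close, the solution is $C\delta$-close at all later times, with $C$ independent of $\sigma$. This is Glimm's estimate \cite{Glimm,Bressan} with the large front omitted from the linear part of the functional. That functional is still nonincreasing and is initially $O(\delta)$, and its decrease controls the change of the large front.

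\medskip\noindent{\bf (C) Local piecewise smooth solutions} \cite{LY}. Suppose that the data are smooth up to a point from both sides, with a small or zero jump there. Locally, the solution has the structure of the corresponding Riemann solution, each wave of zero strength being replaced by a characteristic across which derivatives may jump. It is smooth up to these curves from both sides, except at the center of a fan. No such characteristics occur if the jump is a single front and the data are compatible, for example constant on each side near the jump. The solution continues with the same structure as long as its first derivatives stay bounded, the strengths stay away from zero, and the curves do not meet.

\subsection{Equations for the derivatives}

Write $U_x=\sum w_ir_i(U)$, where the eigenvectors satisfy $\nabla\lambda_i\cdot r_i=e_i$, with $e_1=e_3=1$ and $e_2=0$. John's formulas \cite{John} are
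\begin{align}
(\p_t+\lambda_i\p_x)w_i&=-e_iw_i^2+\sum_{j<k}\gamma_{ijk}(U)w_jw_k,\label{john}\\
\p_tw_i+\p_x(\lambda_iw_i)&=\sum_{j<k}\Gamma_{ijk}(U)w_jw_k.\label{john2}
\end{align}
Across a $j$-characteristic where $U$ is continuous, only $w_j$ can jump. Such curves therefore do not affect the integration of \eqref{john}.

\begin{lemma}\label{jump}
On a $k$-front of strength $a$ and speed $s$ we have $|\dot a|\le C|a|\max|w^\pm|$. For $j\ne k$, the jumps of $(\lambda_j-s)w_j$ and of $w_j$ are bounded by
\begin{equation}\label{jumpest}
C|a|\sum_{i\ne k}|w_i^{\rm in}|+Ca^2\big(|w_k^-|+|w_k^+|\big),
\end{equation}
where ``in'' denotes the side from which the $i$-characteristics arrive. On a $3$-shock,
\begin{equation}\label{reflw}
w_1^-=\tilde\cR w_3^-+O(|w^+|),
\end{equation}
where $\tilde\cR$ is bounded and has the sign of $\cR$.
\end{lemma}

\begin{proof}
Put $f_i=(s-\lambda_i)w_i$. The derivatives of the traces along the front are $\dot U^\pm=\sum f_i^\pm r_i(U^\pm)$, and $|f_k^\pm|\le C|a||w_k^\pm|$. Differentiating the Hugoniot relation gives
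\[
\dot U^+=(I+O(a))\dot U^-+(c_kr_k+O(a))\dot a,\qquad c_k\ne0.
\]
The $k$-th component bounds $\dot a$. The other components give \eqref{jumpest}, once the outgoing terms are absorbed.

On a $3$-shock, \eqref{curve} gives $h\dot\ell-\dot u=\cR(h\dot\ell+\dot u)+O(|w^+|)$ for the left trace. The quantities $h\dot\ell-\dot u$ and $h\dot\ell+\dot u$ are negative multiples of $w_1^-$ and $w_3^-$, respectively.
\end{proof}

\begin{lemma}\label{short}
Suppose that on an interval $U(t_0,\cdot)$ has at most three jumps, all fronts of one family, and that $|U_x|\le G$ elsewhere. Consider the domain of determinacy up to the time $t_0+1/(CG)$ or the first collision. There $U$ has only these fronts, their strengths change by a factor at most $2$, and $|U_x|\le CG$ off them.
\end{lemma}

\begin{proof}
By (A), we may take the data smooth off the jumps and constant on each side near them. A backward characteristic crosses each front at most once. So \eqref{john} and \eqref{jumpest} give $\sup|w|\le CG+C(t-t_0)\sup|w|^2$. Now use (C) and the bound on $\dot a$.
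\end{proof}

\section{Formation of three shocks from smooth data}

\subsection{A single compression wave}

Fix a smooth odd function $\psi$, constant for $y\ge1$, with $\psi'(0)=1$, $\psi'''(0)<0$ and $\psi''<0$ on $(0,1)$. Let $\Phi$ be an integral curve of $r_3$ with $\Phi(0)$ near $U^*$. Put
\[
z_\alpha(x)=\alpha\big(\psi(1)-\psi(x/\alpha)\big).
\]
Then $\Phi(z_\alpha)$ generates a compressive simple wave that breaks at time $1$.

The local part of the next lemma is a variant of the results in \cite{Lebaud,Yin,DY,YZ}, and Step 1 uses the blowup system of \cite{Alinhac,DY}. We give a proof because we need estimates that are uniform on an open set of data and last until the whole compression has been absorbed.

\begin{lemma}\label{form}
There are constants $T_1,C$ with the following property. Let $\alpha>0$ be small, and let $U_0$ be small, smooth and sufficiently close to $\Phi(z_\alpha)$ in $C^4(\mathbb R)$, depending on $\alpha$. Then $U$ is smooth until a time near $1$, when a $3$-shock issues from a single point $O$. For $t\le T_1$, $U$ is locally Lipschitz away from $O$, up to each side of this shock. At $t=T_1$ the shock has strength $\asymp\alpha$, and $|U_x|\le C\alpha^2$ off it. Exactly one $1$-characteristic, exactly one $2$-characteristic and no $3$-characteristic leave $O$.
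\end{lemma}

\begin{proof}
\step{Step 1. The blowup point}
Label the $3$-characteristics by their initial positions $\alpha y$. Put $J=\alpha^{-1}\p_yx$ and $W=Jw_3$. In the variables $(t,y)$, equations \eqref{john}--\eqref{john2} become
\begin{equation}\label{blow}
\begin{cases}
U_t=\sum_{j\le2}(\lambda_3-\lambda_j)w_jr_j,\qquad J_t=W+J\sum_{j\le2}(\nabla\lambda_3\cdot r_j)w_j,\\[3pt]
W_t=W\sum_{j\le2}\Gamma_{3j3}w_j+\Gamma_{312}Jw_1w_2,\\[3pt]
\big(J\p_t+\alpha^{-1}(\lambda_j-\lambda_3)\p_y\big)w_j=G_j(U,J,W,w_1,w_2),\qquad j=1,2,
\end{cases}
\end{equation}
with smooth $G_j$. The simple wave is the solution with $w_1=w_2=0$, $W=-\psi'$ and $J=1-t\psi'$, which is smooth for all $t$.

Choose a smooth nondecreasing $\chi\ge1$, constant near $\pm\infty$, with $\chi'\ge\chi$ on $[-1,1]$. On the simple wave, the derivative of $t/\chi(y)$ along each vector field in \eqref{blow} is at least $1/\chi$. With this function as time, \eqref{blow} is a diagonal hyperbolic evolution system, even where $J\le0$. By continuous dependence, the perturbed solution of \eqref{blow} exists for $t\le2$ and is $C^2$-close to the simple wave. By uniqueness, it represents the classical solution until $J$ first vanishes.

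This happens at one point near $(1,0)$, where $J_y=0$ and $J_{yy}$ is close to $-\psi'''(0)$. Move the origin of $(t,y)$ to that point. If $U_0$ is close enough to $\Phi(z_\alpha)$, then at $t=0$
\begin{equation}\label{pre}
J=(1+O(\alpha^2))(1-\psi'),\qquad W=-\psi'+O(\alpha^2),\qquad w_1,w_2=O(\alpha^2).
\end{equation}

\step{Step 2. Approximate shock solutions}
For small $\rho$, delete the labels $|y|<\rho$ and translate the left part of the profile to close the gap. The Hugoniot curve has second order contact with the integral curve of $r_3$. So, by adding a constant vector of size $O(\rho^3)$ to the left part, we can make the jump a $3$-shock. Since $|U_x|=O(\rho^{-2})$, this changes $W,w_1,w_2$ by $O(\rho)$, and \eqref{pre} persists.

Solve by (C), and let $y_-(t)\le-\rho$ and $y_+(t)\ge\rho$ be the labels entering the shock. Make the bootstrap assumption $|w_1|+|w_2|\le\alpha^{3/2}$. For bounded $t$, \eqref{blow} then gives
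\begin{equation}\label{JW}
\begin{split}
&W=-(1+O(\alpha))\psi'+O(\alpha^2),\\
&J=1-(1+t)\psi'+O(\alpha)\big(\min(1,y^2)+t\big),\\
&\lambda_3^--\lambda_3^+=\alpha(1+O(\alpha))\big(\psi(y_+)+\psi(|y_-|)\big)+O(\alpha^{3/2}t).
\end{split}
\end{equation}
The shock speed is the mean of $\lambda_3^\pm$ up to a quadratic error. Hence
\begin{equation}\label{ode}
\alpha J(t,y_\pm)|\dot y_\pm|=\tfrac12(1+O(\alpha))(\lambda_3^--\lambda_3^+).
\end{equation}

\step{Step 3. Characteristics are absorbed before they focus}
On $(0,1]$ put $q=y/\psi-1$ and $J_*=1-y\psi'/\psi$. Both are $\asymp y^2$, and $q'=J_*/\psi$. Fix $c_0>0$ with $c_0q\le J_*/2$. Define $Y(t)\asymp\sqrt t$ by
\[
(1+c_0)q(Y)=t,\qquad 0\le t\le T_0:=(1+c_0)q(1).
\]
By \eqref{JW}, $J\asymp\min(1,y^2)$ for $|y|\ge Y(t)$, and $J(t,\pm Y)\le(1+O(\alpha))J_*(Y)$.

We claim that $|y_\pm|>Y$. At a first time of equality, say $y_+=Y$, we would have $\dot y_+\le\dot Y$. But \eqref{JW} and \eqref{ode} give
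\[
\dot y_+\ge\big(1-O(\alpha^{1/2})\big)\frac{\psi(Y)}{J_*(Y)}>\frac{\psi(Y)}{(1+c_0)J_*(Y)}=\dot Y.
\]
This proves the claim. Thus $|w_3|\le C/\min(1,y^2)$ off the shock.

Applying \eqref{ode} to the larger of $|y_\pm|$ gives $y_\pm^2\le\rho^2+Ct$. Hence $y_\pm^2\asymp\rho^2+t$. The strength $a$ of the shock therefore satisfies $a\asymp\alpha|y_\pm|$ and $a^2|w_3^\pm|\le C\alpha^2$.

\step{Step 4. The transversal components}
Along a $1$- or $2$-characteristic, $y$ is monotone and $|w_3|\,dt\le C\alpha|W||dy|$. Also $|w_3|\le C\alpha^2$ for $|y|\ge1$. So $\int|w_3|\,dt\le C\alpha$ along it. It crosses the shock at most once. Now \eqref{john} and \eqref{jumpest} give $|w_1|+|w_2|\le C\alpha^2$, which closes the bootstrap on $[0,T_0]$.

At $t=T_0$ only labels with $|y|\ge1$ remain, so $|U_x|\le C\alpha^2$. Let $\rho\to0$ by (A), and continue to the original time $T_1=T_0+2$ by Lemma \ref{short}.

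Finally, $\int|U_x|\,dt$ is bounded along $1$- and $2$-characteristics. Their flows are thus bi-Lipschitz uniformly in $\rho$, which gives uniqueness at $O$. A $3$-characteristic present at a time $t>0$ has $|y|\ge Y(t)$, so it does not come from $O$.
\end{proof}

\subsection{The initial data}

Take $\Phi(0)=U^*$ and consider first the data $\Phi(z_\sigma)$, with $\sigma$ small. By Lemmas \ref{form} and \ref{short}, for $T_1\le t\le T:=2\sigma^{-3/2}$ the solution has one shock, the \emph{main shock}, and $|U_x|\le C\sigma^2$ off it. At time $T_1$ it is constant on each side of a fixed bounded interval. By (B), it stays $C\sigma^2$-close to a shock of strength $\asymp\sigma$.

Let $(t_1,X_1)$ be the point of the main shock with $t_1=\sigma^{-3/2}$. Denote the states and the speed there by $U_\pm$ and $s$, and put $\bar\lambda_i=\lambda_i(U_-)$. The \emph{Doppler factor} of this shock is
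\begin{equation}\label{N}
N=\frac{(\bar\lambda_3-\bar\lambda_2)(s-\bar\lambda_1)}{(\bar\lambda_3-s)(\bar\lambda_2-\bar\lambda_1)}.
\end{equation}
By (A) and the Lipschitz bounds, $U_\pm$ depend continuously on $\sigma$. Since $N\to\infty$ as $\sigma\to0$, the factor $N$ takes every sufficiently large value.

The backward $3$-characteristic from the left side of $(t_1,X_1)$ separates from the shock at a rate $\asymp\sigma$. It reaches $t=0$ at a point $x_0$ with $-x_0\asymp\sigma^{-1/2}$. For small $\nu$, and for $0<\alpha\le\nu^2$ and $0<\alpha'\le\alpha^3$, define
\begin{equation}\label{data}
\bar U(x)=\Phi\Big(z_\sigma(x)+z_{\alpha'}\Big(\frac{x-x_0}{\nu^2}\Big)+z_\alpha\Big(\frac{x-x_0+\nu}{\nu^2}\Big)\Big)
\end{equation}
on an interval $I$ containing all the domains of dependence used below. To the left of $I$, let the argument of $\Phi$ return monotonically to $0$. The total variation of $\bar U$ is $O(\sigma)$.

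Let $B$ be a large number. We say that $U$ has an \emph{$\ve$-triple of scale $g$} at $(\hat t,X)$ if the following hold on the interval $|x-X|\le Bg$:
\begin{itemize}
\item $U(\hat t,\cdot)$ has exactly three jumps, all $3$-shocks, located at $X-j(\bar\lambda_3-s)g$ for $j=0,1,2$;
\item the strengths $a$ and $b$ of the shocks with $j=1$ and $j=2$ satisfy $0<a\le b^2$;
\item $|U_x|\le\ve/g$ off the jumps.
\end{itemize}

\begin{lemma}\label{init}
Fix a small $\sigma$, and any $B,\ve,\delta>0$. Suppose that $\nu$ is small enough, and that $d$ is small enough depending on $\nu,\alpha,\alpha'$. Then every solution with data \eqref{open} has an $\ve$-triple of scale $\asymp\nu$ near $(t_1,X_1)$. On the interval of the triple it is $\delta$-close to $(U_-,U_+)$.
\end{lemma}

\begin{proof}
Up to the time $\nu^2T_1$, the two small compressions have disjoint domains of influence. By Lemma \ref{form}, localized and rescaled, they produce shocks $R_0$ (leading) and $R_1$ (trailing). Their strengths are $\asymp\alpha'$ and $\asymp\alpha$, and $|U_x|\le C\alpha^2/\nu^2\le C\nu^2$ around them. The main shock forms in a separate region.

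By Lemma \ref{short}, these are the only fronts until the first collision or the time $T$, and $|U_x|\le C\sigma^2$ for $t\ge T_1$. The distance $D$ between $R_0$ and $R_1$ satisfies $|\dot D|\le C\sigma^2D+C\alpha$. It therefore stays in $[\nu/2,2\nu]$.

As $\nu,d\to0$, the solution converges to the one with data $\Phi(z_\sigma)$, locally uniformly off the main shock. The curves $R_0,R_1$ converge to the characteristic from $x_0$, which meets the main shock transversally at $(t_1,X_1)$. So, shortly before $R_0$ reaches the main shock, there is a time at which the three shocks are equally spaced. The other requirements hold because $g\asymp\nu$, $|U_x|\le C\sigma^2$ and $\alpha'\le\alpha^3$.
\end{proof}

\section{Accumulation of shocks and proof of Theorem \ref{main}(ii)}

In this section $\cR>0$. We fix a large integer $m$ and take
\[
N=m+2+\theta,\qquad \Delta=N(N-1)\theta,
\]
where $\theta>0$ is small depending on $m$. The number $B$ is large and depends only on $m$. The parameters are chosen in the order $m,B,\theta,\ve,\delta$.

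\subsection{The model pattern}

Rescale a triple so that $g=1$ and $(\hat t,X)=(-1,-s)$. In the \emph{model}, the main shock is the line $x=st$, and $i$-waves behind it travel with speed $\bar\lambda_i$. An $i$-wave is labelled by the value of
\[
\xi_i=\frac{\bar\lambda_it-x}{\bar\lambda_i-s}.
\]
On the main shock $\xi_1=\xi_2=\xi_3=t$, and everywhere
\begin{equation}\label{web}
\xi_3-\xi_2=N(\xi_1-\xi_2).
\end{equation}
Write $R_\zeta$ and $L_\zeta$ for the $3$-shock and the $1$-shock with label $\zeta$, and $[\zeta]$ for the strength of $R_\zeta$. The triple provides $R_0$ and $R_1$. Write $C(\zeta,\zeta')$ for the contact born at $(\xi_1,\xi_3)=(\zeta,\zeta')$. Lemma \ref{inter} gives four rules.
\begin{itemize}
\item[(a)] $R_\zeta$ reaches the main shock at time $\zeta$. It creates $L_\zeta$ and a positive contact $C(\zeta,\zeta)$, both of strength $\asymp[\zeta]$.
\item[(b)] If $R_{\zeta'}$ crosses $L_\zeta$, it creates $C(\zeta,\zeta')$. This contact is positive if $L_\zeta$ is the stronger shock, and negative if it is the weaker.
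\item[(c)] $L_{\zeta''}$ crosses $C(\zeta,\zeta')$ exactly when $\zeta''>\zeta$. By \eqref{web}, it creates a $3$-wave with label
\begin{equation}\label{rule}
\zeta'+N(\zeta''-\zeta).
\end{equation}
This wave is a shock if the contact is positive, and a fan if it is negative.
\item[(d)] A $3$-shock crossing a positive contact creates a $1$-fan.
\end{itemize}
Fans are continuous and create no fronts in the model. For $0\le j\le m$ put
\[
Q_j=N^2+jN(N-1),\qquad P_j=Q_j-(N-1),\qquad Z=N+N(N-1)^2.
\]
The choice of $N$ is made so that
\begin{equation}\label{key}
Z-Q_m=N(N-1)(N-2-m)=\Delta.
\end{equation}
Let $\Omega$ be the trapezoid given by
\[
-1\le t\le Q_m-\Delta/2,\qquad \xi_3\le Z+\tfrac34(N-1)^2,
\]
with a space-like right side that stays at distance at least $1$ from the main shock.

\begin{lemma}\label{model}
Let $a\le b^2$ with $b$ small, and suppose that strengths change only by bounded factors between collisions. Then the $3$-waves created in $\Omega$ are exactly the following, where $0\le j<m$.
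\[
\begin{array}{c|c|c|l}
\text{$1$-shock}&\text{contact}&\text{new label}&\text{new wave}\\\hline
L_1&C(0,0)&N&\text{shock, }\asymp ab\\
L_1&C(0,1)&N+1&\text{fan}\\
L_N&C(1,1)&P_0&\text{shock, }\asymp ab^2\\
L_N&C(0,0)&Q_0&\text{shock, }\asymp a^2b\\
L_N&C(0,1)&N^2+1&\text{fan}\\
L_{Q_j}&C(P_j,P_j)&P_{j+1}&\text{shock, }\asymp[P_j][Q_j]\\
L_{Q_j}&C(P_j,Q_j)&Q_{j+1}&\text{shock, }\le C[P_j]^3[Q_j]^2\\
L_{P_0}&C(N,N)&Z&\text{shock, }\asymp a^2b^3
\end{array}
\]
All $1$-shocks come from rule (a), and all $1$-fans have $\xi_1\le P_m+1$. There are finitely many collisions. Each involves exactly two fronts, and none lies on $\p\Omega$. Moreover, $[Q_m]\le[Z]^2$.
\end{lemma}

\begin{proof}
Follow the collisions in order of time. A shock $R_{\zeta'}$ born on $L_{\zeta''}$ crosses exactly those $L_\zeta$ with $\zeta''<\zeta<\zeta'$. So rule (b) yields only $C(0,1)$, the contacts $C(P_j,Q_j)$, and the contacts $C(\zeta,Z)$ with $\zeta\ge Q_0$.

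The contact $C(0,1)$ is negative because $a\ll b$. Next, $[Q_0]/[P_0]\le Cb$, and inductively $[Q_{j+1}]/[P_{j+1}]\le C[P_j]^2[Q_j]$. So every $C(P_j,Q_j)$ is positive. Finally, $[Q_0]\gg[Z]\gg[P_1]\asymp a^3b^3$, so every $C(\zeta,Z)$ has nonzero strength. The table now follows from \eqref{rule} and Lemma \ref{inter}.

Every other use of rule (c) falls into one of three cases.
\begin{itemize}
\item $\zeta\le N$ and $\zeta''\ge P_0$, with $\zeta\le1$ or $\zeta''\ge Q_0$. The label is at least $N\zeta''-(N-1)\zeta\ge Z+(N-1)^2$.
\item $\zeta\in\{P_j,Q_j\}$ and $\zeta''\ge P_{j+1}$. The label is at least $P_0+N(N-1)^2=Z+(N-1)^2$.
\item $\zeta'=Z$. The label is at least $Z+N(N-1)$.
\end{itemize}
All these collisions lie outside $\Omega$.

No $3$-shock crosses $C(0,1)$, since all new ones are born to its right. None crosses a contact $C(\zeta,Z)$, since none has a label above $Z$. So $3$-shocks cross only positive contacts, and create only fans there. By \eqref{web}, these fans have $\xi_1\le P_m+(Z-P_m)/N\le P_m+1$.

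At a collision of three fronts, rule (c) would produce the label of the incoming $3$-shock a second time. This does not happen, since $0$, $1$ and the labels in the table are distinct. Every collision has $\xi_3\le Z$, $\xi_1\le P_m+1$ and $0\le t\le(\xi_1+\xi_3)/2<Q_m-1$, so it is interior to $\Omega$. Lastly, $[Q_m]\le Ca^7b^8\ll a^4b^6\asymp[Z]^2$.
\end{proof}

\subsection{The solution follows the model}

\begin{proposition}\label{ren}
Let $\theta,\ve,\delta$ be successively small. Suppose that $U$ has an $\ve$-triple of scale $1$ at $(-1,-s)$, and is $\delta$-close to $(U_-,U_+)$ for $t\ge-1$. Then the following hold in $\Omega$, with its left side tilted to the speed $\bar\lambda_3+\sqrt\delta$.
\begin{itemize}
\item[(1)] $U$ has exactly the fronts of the model, displaced by $O(\delta)$, with strengths as in Lemma \ref{model}.
\item[(2)] Off the fronts, $|U_x|\le C_0\ve$ ahead of the main shock, and also behind it in the set
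\[
\mathcal G=\{\xi_1\ge P_m+2,\ \xi_2\ge P_m-\tfrac12\}.
\]
The constant $C_0$ is independent of $\theta$.
\end{itemize}
\end{proposition}

\begin{proof}
Constants in $O(\cdot)$ may depend on $m$ and $\theta$. Constants called $C_0$ do not depend on $\theta$. None depends on $\ve,\delta,a,b$, or on the parameter $\rho$ below, which is taken small last.

\step{Step 1. Approximate solutions}
Approximate the data on the base of $\Omega$ by data with the same jumps that are smooth elsewhere and constant on each side near the jumps. Solve by (C).

When two approaching fronts are at distance $\rho$, \emph{restart} the solution. On an interval of length $O(\rho)$ containing both fronts, replace the profile by the Riemann solution between its two end states, evaluated at time $\rho$. Round off the corners by composing with a function whose slope lies in $[0,1]$. After a restart, each value of $w_i$ is of one of two kinds:
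\begin{itemize}
\item it belongs to an inserted $i$-fan, and then $0\le w_i\le1/\rho$;
\item it is an old value, taken within distance $O(\rho)$, multiplied by a number in $[0,1]$.
\end{itemize}
In the second case we continue backward characteristics from that old point. Each restart costs $O(\rho)$ in $L^1$. By (B), the approximation is $O(\delta)$-close to $(U_-,U_+)$ as long as the number of restarts is bounded.

\step{Step 2. The fronts}
Choose $\tau>0$ so small that the discs of radius $C_0\tau$ around the collisions of the model are disjoint and meet only the fronts through their centers. A \emph{young $i$-fan} is the set swept out, during the time $\tau$ after a restart, by the $i$-characteristics from an inserted $i$-fan. We make the bootstrap assumption
\begin{equation}\label{boot}
|w_i|\le\Lambda\quad\text{outside the young $i$-fans},\qquad i=1,2,3,
\end{equation}
where $\Lambda$ is a large multiple of $1/\tau$.

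By induction over the collisions, the fronts then follow the model. Indeed, all speeds are within $O(\delta)$ of the model speeds, and the collisions of the model are binary and transversal. A young fan moves away from the fronts born with it, so it meets no front. By Lemma \ref{jump}, strengths change between collisions by factors $e^{O(\Lambda)}$. At a restart the outgoing strengths are those of Lemma \ref{inter}, up to $O(\rho)$. Thus Lemma \ref{model} applies, and all strengths are bounded away from zero uniformly in $\rho$.

The young fans are disjoint. So at each point at most one $|w_i|$ exceeds $\Lambda$, and on a front none does.

\step{Step 3. Integrals along transversal characteristics}
We claim that along every $i$-characteristic
\begin{equation}\label{trans}
\int|w_j|\,dt=O(\delta),\qquad j\ne i.
\end{equation}
It suffices to work between two restarts. By \eqref{john2},
\begin{equation}\label{bal}
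\p_t|w_j|+\p_x(\lambda_j|w_j|)\le C\sum_{k<l}|w_kw_l|\le C\Lambda|w|.
\end{equation}
Since $\int|w|\,dx=O(\delta)$, the integral of the right side is $O(\delta)$. The lateral sides of $\Omega$ and the $j$-fronts can only absorb $|w_j|$. Across a small front of another family, the flux of $|w_j|$ changes by $O(\delta)$, by \eqref{jumpest}.

Integrate \eqref{bal} over the whole slab for $j=3$, and over the part ahead of the main shock for $j=1,2$. This shows that the total flux into the main shock is $O(\delta)$. By \eqref{jumpest}, so is the flux of $|w_1|$ and $|w_2|$ out of it. Now integrate \eqref{bal} over the region on the side of the $i$-characteristic from which $j$-characteristics arrive. This gives \eqref{trans}.

\step{Step 4. Closing the bootstrap}
By \eqref{john} and \eqref{trans}, along an $i$-characteristic
\[
\dot w_i=-e_iw_i^2+f_1w_i+f_0,\qquad\int(|f_1|+|f_0|)\,dt=O(\delta).
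\]
At each small front, $w_i$ jumps by $O(\delta)$. Consider an arc that starts at a time $t'$ and does not cross the main shock. On it, $|w_2|\le2|w_2(t')|+O(\delta)$ if $i=2$. If $i=1,3$ and $w_i(t')\ge-C_0\ve$, comparison with $\dot w=-w^2$ gives
\begin{equation}\label{ric}
-4C_0\ve\le w_i(t)\le2\min\Big(|w_i(t')|,\frac1{t-t'}\Big)+O(\delta).
\end{equation}
Here we used that $\ve Z$ is small and that $\delta\ll\ve$.

We apply these bounds in three rounds. First, $|w|\le C_0\ve$ ahead of the main shock. Second, every $3$-characteristic behind it starts on the base of $\Omega$ or in an inserted fan. So $-C_0\ve\le w_3\le3/\tau$ outside the young $3$-fans. Third, by \eqref{jumpest}, \eqref{reflw} and $\cR>0$, the values leaving the main shock satisfy
\[
-C_0\ve\le w_1\le C_0/\tau,\qquad |w_2|\le C_0/\tau.
\]
Bounds of the same form follow for $w_2$ everywhere, and for $w_1$ outside the young $1$-fans. This improves \eqref{boot}. In the young fans $|w|\le C/\rho$. By (C), the approximation exists in all of $\Omega$.

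\step{Step 5. The set $\mathcal G$ and the limit}
The only $3$-fans have labels $N+1$ and $N^2+1$. So \eqref{ric} gives $|w_3|\le C_0\ve$ for $\xi_3\ge N^2+2$. Hence $|w|\le C_0\ve$ on the main shock for $t\ge N^2+3$. The backward $1$- and $2$-characteristics from $\mathcal G$ reach this part of the main shock, because all $1$-fans have $\xi_1\le P_m+1+O(\delta)$. Thus $|w|\le C_0\ve$ in $\mathcal G$.

Let $\rho\to0$. By (A), the approximations converge to $U$. Along a subsequence the fronts converge uniformly. The bounds on the strengths and the local Lipschitz bounds pass to the limit.
\end{proof}

\begin{remark}\label{neg}
Let $\cR<0$ in \eqref{euler}, with no condition on the fractional part of $N$. Steps 1--4 then apply to the smaller trapezoid $\xi_3\le3/2$, $-1\le t\le\frac{3}{2(N+1)}$. Its only collision is that of $R_0$ with the main shock, which creates a contact and a $1$-fan. There is no $3$-fan, so the sign of $\cR$ is not needed in Step 4. In the model, $R_1$ crosses the $1$-fan at $t=\frac1{N+1}$, and would reach the contact only at $t=\frac2{N+1}$. Near the crossing, $U$ is Lipschitz on each side of $R_1$, uniformly in $a$ and $b$.
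\end{remark}

\subsection{Proof of Theorem \ref{main}(ii)}

By \eqref{53}, $\cR>0$. Choose $\sigma$ with $N=m+2+\theta$. It is as small as we please if $m$ is large. Lemma \ref{init} provides a first $\ve$-triple, which is $(\delta/C)$-close to $(U_-,U_+)$. Extend it by constants outside its interval. Since $B$ is large, this does not change $U$ in the regions used below. By (B), $U$ is then $\delta$-close at \emph{all} later times.

Apply Proposition \ref{ren}. By \eqref{key}, at some time $Q_m-\Delta+O(\delta)$ the main shock, $R_{Q_m}$ and $R_Z$ are equally spaced, with scale $g'=\Delta+O(\delta)$. If $\theta$ is small, the interval of radius $Bg'$ about the main shock lies in $\Omega$, and its left half lies in $\mathcal G$. It contains no other front. On it $|U_x|\le C_0\ve\le\ve/g'$, and $0<[Q_m]\le[Z]^2$. So $U$ has a new $\ve$-triple.

By induction there are triples at points $(\hat t_n,\hat x_n)$, with scales $g_n$ such that
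\[
\Delta/2\le g_{n+1}/g_n\le2\Delta,\qquad 0<\hat t_{n+1}-\hat t_n\le(Z+1)g_n.
\]
These points converge to a point $(t_*,x_*)$ with $t_*<T$. The $n$-th stage creates new fronts of all three families within distance $O(g_n)$ of it.

It remains to find the jumps at time $t_*$. Use the units of the $n$-th stage. Since $(\bar\lambda_2-\bar\lambda_1)/(s-\bar\lambda_1)$ is close to $1/2$, the contact $C(P_m,P_m)$ meets the top of $\Omega$ at a point with
\[
0.4(N-1)\le\xi_1-P_m\le0.6(N-1),\qquad \xi_3\le P_m+0.6N(N-1).
\]
An interval about this point, of length independent of $\theta$, lies in $\mathcal G\cap\Omega$ and contains no other front. The time remaining until $t_*$ is at most $4(Z+1)\Delta$. For small $\theta$, Lemma \ref{short} shows that the contact survives until $t_*$. In the original units it is then at distance $\asymp g_n$ from $x_*$. This holds for every $n$. \qed

\section{Accumulation of weak singularities and proof of Theorem \ref{main}(i)}

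For $\gamma>5/3$, part (i) follows from part (ii). We now take $1<\gamma\le5/3$, so that $\cR<0$. The role of the two small shocks will be played by two weak singularities, beginning with the edges of the fan in Remark \ref{neg}. The creation of singularities at crossings of characteristics was studied for semilinear systems by Rauch--Reed \cite{RR}. We prove the two versions of this principle that we need.

\subsection{Propagation and creation of singularities}

The first lemma says that a single singular characteristic does not branch.

\begin{lemma}\label{nobranch}
Let $U$ be a Lipschitz solution near a point $(t_0,\hat x)$, and let $\Gamma$ be the $j$-characteristic through that point. If $U$ is smooth off $\Gamma$ for $t<t_0$, then it is smooth off $\Gamma$ in a full neighbourhood of the point.
\end{lemma}

\begin{proof}
Let $y$ label the $j$-characteristics by their positions at a time just before $t_0$, with $y=0$ on $\Gamma$. Put $J=\p_yx\asymp1$, $Y=(U,J,Jw_j)$ and $V=(w_i)_{i\ne j}$. As in \eqref{blow}, these bounded functions satisfy, in the sense of distributions,
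\begin{equation}\label{YV}
\p_tY=\mathcal F(Y,V),\qquad J\p_tV_i+(\lambda_i-\lambda_j)\p_yV_i=G_i(Y,V),
\end{equation}
with smooth right sides.

Suppose that $\p_t^kV$ is bounded for $k<n$. Then $\p_t^kY$ is bounded for $k\le n$. So $\p_t^{n-1}V$ solves a diagonal semilinear system whose coefficients are Lipschitz in $t$. By integration along characteristics, it is Lipschitz in $t$ wherever it is determined by data with this property.

We use this induction twice. First take $y$ as the evolution variable, starting from a segment $y={\rm const}\ne0$ in $t<t_0$. This bounds all $t$-derivatives near a segment $\{t=t',\ |y|\le y_0\}$ with $t'<t_0$. Next take $t$ as the evolution variable in $[t',t'']\times[-y_0,y_0]$. Here $t''>t_0$ is so close to $t_0$ that $U$ is smooth near the lateral sides. This bounds all $t$-derivatives in the rectangle.

Finally, $Y(t',\cdot)$ is smooth for $y\ne0$. The second equation of \eqref{YV} expresses $\p_y^nV$ through derivatives of lower order in $y$. The first equation then bounds $\p_y^nY$. By induction, all derivatives are locally bounded for $y\ne0$.
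\end{proof}

An \emph{$i$-line} is an $i$-characteristic across which $U$ is continuous but not smooth, and up to which $U$ is smooth from both sides. Its \emph{order} $k\ge1$ is the lowest order of a derivative that jumps. The jump of $\p_x^kU$ is parallel to $r_i$ and satisfies a homogeneous linear equation along the line. So the order is constant between crossings.

\begin{lemma}\label{lines}
In each of the following cases, suppose that only the two curves named arrive at the meeting point.
\begin{itemize}
\item[(1)] A $1$-line and a $3$-line cross and create nothing.
\item[(2)] A $1$-line and a $2$-line cross and create a $3$-line. A $3$-line and a $2$-line cross and create a $1$-line.
\item[(3)] A $3$-line reaching a weak $3$-shock from behind, or a $1$-line reaching it from ahead, produces a $1$-line and a $2$-line behind the shock.
\end{itemize}
\end{lemma}

\begin{proof}
By (C), the solution is smooth up to all outgoing curves. We must decide across which of them some derivative jumps.

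(1) The entropy is smooth, so no $2$-line is created. The restriction of $U$ to either line has a lowest order jump at the crossing. This determines the order of the other line on both sides, so both lines continue.

(3) Differentiate \eqref{curve} along the shock. The lowest order jumps of the traces satisfy the linearized interaction equations. By Lemma \ref{inter}(2) and (3), the two outgoing amplitudes are nonzero multiples of the incoming one, since $\cR\ne0$, $h'>0$ and $H'>0$.

(2) By symmetry, it suffices to treat a $1$-line of order $k$ that meets the $2$-line $x=0$, of order $l$, at the origin. Thus $S=S(x)$, and its first derivative to jump is $S^{(l)}$. Consider the trace $(u,p)(t,0)$. Its lowest order jump at $t=0$, computed from the left, is in the direction $r_1$. Computing it from the right, we see that the transmitted $1$-line has order $k$, and that no derivative of order at most $k$ jumps across the outgoing $3$-characteristic. Put $A_\pm=p_t/c\pm u_t$. Then $\p_t^{k-1}A_-$ jumps at $t=0$, and $\p_t^{k-1}A_+$ does not.

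Let $D=\p_x-c^{-1}\p_t$, which is tangent to the $1$-characteristics. Regard $c$ as a function of $(p,S)$. The equations $p_x=-u_t$ and $u_x=-p_t/c^2$ give $Dp=-A_+$ and
\begin{equation}\label{A}
\begin{split}
DA_+&=-\frac2c\,\p_tA_+-\frac{A_++A_-}{2c}\,(c_SS'-c_pA_+),\\
DA_-&=-\frac{A_++A_-}{2c}\,(c_SS'+c_pA_-).
\end{split}
\end{equation}
So $D^np$ is a polynomial in the quantities $\p_t^{i-1}A_\pm$ and $S^{(i)}$, with coefficients depending on $(p,S)$. If these quantities are given the weight $i$, it is homogeneous of weight $n$. Discard the monomials of degree at least $3$, and those that contain $A_+$ or its derivatives, or no derivative of $S$. Induction in \eqref{A} shows that what remains is
\begin{equation}\label{coef}
\frac{c_S}{2c}\sum_{i=0}^{n-2}\Big(-\frac2c\Big)^iS^{(n-1-i)}\,\p_t^iA_-.
\end{equation}

Take $n=k+l$, and suppose that no derivative of order at most $n$ jumps across the outgoing $3$-characteristic. The function $D^np$ is continuous across the $1$-line. Hence its limits at the origin along $x=0+$, from $t>0$ and from $t<0$, agree. The same holds along $x=0-$. Subtract these two identities.

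A monomial contributes to this double difference only if it contains a derivative of $S$ of weight at least $l$ and a factor $\p_t^{i-1}A_\pm$ of weight at least $k$. By \eqref{coef}, the result is
\[
0=\frac{c_S}{2c}\Big(-\frac2c\Big)^{k-1}\big(\text{jump of }S^{(l)}\big)\big(\text{jump of }\p_t^{k-1}A_-\big).
\]
Since $c_S\ne0$, this is a contradiction.
\end{proof}

\subsection{The recurrent pattern of weak singularities}

Consider any weak $3$-shock. A \emph{pair of scale $g$} consists of two $3$-lines behind it, or two $1$-lines ahead of it, that reach it at times $\hat t$ and $\hat t+g$. We require that at time $\hat t-g$, within distance $B'g$ of the shock, $U$ is smooth off these three curves and up to them from both sides.

\begin{proposition}\label{weak}
Fix a weak $3$-shock with Doppler factor $1+K$, where $K=m+\theta$, $m\ge3$ is an integer, and $\theta>0$ is small depending on $m$. There are $B',\delta'>0$ with the following property. Suppose that $U$ has a pair of scale $g$. Suppose also that, within distance $B'g$ of the first arrival point, $U$ is Lipschitz on each side of its shock and within $\delta'$ of the two fixed states. Then infinitely many $2$-lines issue from the shock in a bounded time interval.
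\end{proposition}

\begin{proof}
Normalize the arrival times to $0$ and $1$, and use the labels of \S4.1 with $N=1+K$. By Lemma \ref{lines}, $2$-lines are created only at the shock, and their labels are the arrival times.

Suppose that a $3$-line with label $\zeta$ crosses the $2$-line with label $\eta$, or that a line arrives at the shock at time $\eta=\zeta$. This produces a $1$-line. By \eqref{web}, on each $2$-line $\eta'<\eta$ that $1$-line creates a $3$-line with label
\[
\zeta+K(\eta-\eta').
\]
The choice $(\eta,\eta')=(1,0)$ gives successively the labels $1+jK$, $j\ge1$. The choice $\zeta=\eta=1+K$, $\eta'=1$ gives
\[
Z'=1+K+K^2=\big(1+(m+1)K\big)+K\theta.
\]
Before the time $Z'-K\theta$, every other choice has $\zeta\ge1+K$ and $\eta-\eta'\ge K$, with $\zeta\ge1+2K$ or $\eta-\eta'\ge K+1$. Its label is at least $Z'+K$.

So in the trapezoid $\xi_3\le Z'+1$, $-1\le t\le Z'-\frac32K\theta$, the pattern is finite. Each label is produced once, so all crossings are binary. They are also transversal and interior to the trapezoid. For small $\delta'$ the actual lines follow this pattern, by Lemma \ref{lines} and (C). The continuation criterion in (C) holds by the Lipschitz hypothesis.

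The $3$-lines with labels $Z'-K\theta$ and $Z'$ reach the shock at times differing by $K\theta+O(\delta')$. The preceding arrival is earlier by $K$. Near the time $Z'$, all other lines are therefore at a distance from the shock that is bounded below independently of $\theta$. For small $\theta$, these two lines form a new pair, of scale at most $2K\theta<1/2$. Iterate. The durations of the stages are summable, all stages stay in the given neighbourhood if $B'$ is large, and each creates new $2$-lines.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}

\step{Step 1. Choice of the data}
Fix a small $\sigma$. Choose $\ve,\delta$ for Remark \ref{neg}, and then $\nu$ for Lemma \ref{init}. Consider first the data \eqref{data} without the term $z_{\alpha'}$. The forward $1$-characteristic from $(t_1,X_1)$ meets $R_1$ at a point $E$. The Doppler factor of $R_1$ at $E$ is continuous in $\alpha$ and tends to infinity as $\alpha\to0$. Choose $\alpha$ so that this shock satisfies the hypothesis of Proposition \ref{weak}.

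Now take $\alpha'$ small, and then $d$ small. By Remark \ref{neg}, the collision of $R_0$ with the main shock creates a $1$-fan that crosses $R_1$. As $\alpha',d\to0$, both edges of the fan meet $R_1$ at points tending to $E$. The Lipschitz bound near $E$ is uniform, and the states there converge. So the two arrival times differ by an arbitrarily small $g>0$, and the Lipschitz and closeness hypotheses of Proposition \ref{weak} hold.

\step{Step 2. Singularities before the first collision}
Suppose that $U$ is piecewise smooth. Discard the arcs near which $U$ is smooth. Before the first collision, $U$ is locally Lipschitz up to the three shocks, except at their formation points. By (C) and Lemma \ref{nobranch}, new arcs can start only at a formation point or at a point where at least two arcs arrive. By Lemma \ref{form}, a formation point emits at most one $1$-arc and one $2$-arc besides the shock. We follow the finitely many end points in order of time, and treat the regions from right to left.

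There is no arc ahead of the main shock. Between the main shock and $R_0$ there are at most the two arcs from the formation point of the main shock. They cross $R_0$ at two well separated times of order $\sigma^{-1/2}$.

So $R_0$ emits arcs from at most three points. These arcs cross the layer between $R_0$ and $R_1$, whose width is $\asymp\nu$, without meeting each other. Hence $R_1$ emits arcs from at most seven points. Their times are $O(\sigma^{-1/2})$ and differ by at least $\nu/C$.

Take a $3$-characteristic starting at distance $c_1\nu$ behind the compression that forms $R_1$, where $c_1$ is a small constant. As in Lemma \ref{init}, it stays at distance $\asymp c_1\nu$ from $R_1$. No arc enters the strip between it and $R_1$ from the left. The arcs from the seven points leave the strip without meeting. So no other arc is created in it.

Since $t_1=\sigma^{-3/2}$, all these arcs have left long before the first collision. Up to and including the collision time, $U$ is therefore smooth up to the three shocks in the region extending from this strip to beyond the main shock.

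\step{Step 3. Conclusion}
Apply (C) at the collision. The edges of the fan are $1$-lines of order $1$. Near $E$ they are the only singular curves arriving at $R_1$, so they form a pair of scale $g$. By Proposition \ref{weak}, infinitely many $2$-lines start in a compact subset of $(0,T)\times\mathbb R$. This contradicts local finiteness. \qed

\section{Application to 2-D steady supersonic flows}

Consider the steady Euler equations of a polytropic gas with a given Bernoulli constant,
\begin{equation}\label{st}
{\rm div}(\varrho\mathbf v)=0,\qquad {\rm div}(\varrho\mathbf v\otimes\mathbf v)+\nabla p=0,\qquad \frac{|\mathbf v|^2}{2}+\frac{\gamma p}{(\gamma-1)\varrho}={\rm const}.
\end{equation}
The energy equation follows from these. Let $U^*$ be a uniform flow in the $x_1$-direction with Mach number $M>1$. Near $U^*$, \eqref{st} is a strictly hyperbolic $3\times3$ system with $t=x_1$ and $x=x_2$. Its extreme fields are genuinely nonlinear, and its middle field is linearly degenerate. The contacts are slip lines.

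\begin{theorem}\label{steady}
Let $\gamma>1$, and suppose that
\begin{equation}\label{mach}
0<\frac{M^2-2}{M^2-1}<2\sqrt{\frac{\gamma-1}{\gamma+1}}.
\end{equation}
Then conclusion (ii) of Theorem \ref{main} holds for \eqref{st}. In particular, for an open set of arbitrarily small smooth perturbations of $U^*$ on $x_1=0$, the flow has infinitely many shocks and slip lines in a bounded region.
\end{theorem}

For air ($\gamma=1.4$), condition \eqref{mach} is $\sqrt2<M<2.539\ldots$. For $\gamma\ge5/3$ it is $M>\sqrt2$.

\begin{proof}
The proof of Theorem \ref{main}(ii) used only the general structure of the system, the form \eqref{curve} of the wave curves, the signs \eqref{signs}, the inequality $\cR>0$, and the relation $\lambda_1+\lambda_3=2\lambda_2$ at $U^*$. The last relation holds by symmetry.

Let $u$ be the flow angle and $\vt=\log(p/\varrho)$. By Bernoulli's law, the Mach number is a function of $\vt$, with $dM^2/d\vt=-M^2-\frac{2}{\gamma-1}$. The Prandtl--Meyer relation and the shock polar \cite{CF} give \eqref{curve} with the same $\Theta$, and with
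\[
h=\frac{\sqrt{M^2-1}}{\gamma M^2},\qquad \tan F=\frac{z}{\gamma M^2-z}\sqrt{\frac{M^2-1-\omega z}{1+\omega z}}\qquad(z=e^\alpha-1>0).
\]
Thus $h'>0$ exactly when $M^2>2$. Taylor expansion gives the classical third order difference between a shock and an isentropic compression:
\[
F(\alpha,\vt)-\int_0^\alpha h(\vt+\kappa z)\,dz=\frac{(\gamma+1)h}{96\gamma^2}\Big((\gamma+1)\Big(\frac{M^2-2}{M^2-1}\Big)^2-4(\gamma-1)\Big)\alpha^3+O(\alpha^4).
\]
Under \eqref{mach}, the coefficient of $\alpha^3$ is negative. Since $\Theta(\sigma)=\kappa\sigma+O(\sigma^3)$, formula \eqref{refl} gives $\cR>0$ for all weak shocks near $U^*$.
\end{proof}

\end{document}
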